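\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{maindef}[maintheorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\cpbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\TB}{TB}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Slicing numbers are not bounded by the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Owens gave an obstruction to slicing a knot by crossing changes when the number of changes
of one sign is as small as the signature allows. For a class of knots which includes all
nontrivial positive knots, we give an obstruction with no restriction on the numbers of
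changes. It follows that knots of genus one can have arbitrarily large slicing number,
four-dimensional clasp number and unknotting number. More precisely, for any $1\le g\le c$
there is a knot of slice genus $g$ for which these three invariants and Livingston's
invariant $U_s$ all equal $c$. The knot may be chosen to be two-bridge, or to be
topologically slice. The proof compares two estimates for the energy of an instanton on the
trace of zero surgery.
\end{abstract}

\maketitle

\section{Introduction}

Let $u(K)$ be the unknotting number of a knot $K\subset S^3$ and $g_s(K)$ its smooth slice
genus. Consider all ways of turning $K$ into a slice knot by changing $r_+$ positive and
$r_-$ negative crossings. The least value of $r_++r_-$ is the slicing number $u_s(K)$, and the
least value of $\max(r_+,r_-)$ is Livingston's invariant $U_s(K)$ \cite{liv}. Such crossing
changes give an immersed disk in $B^4$ with $r_+$ positive and $r_-$ negative double points.
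Among all normally immersed disks bounded by $K$, let $c^*(K)$ be the least number of double
points (the four-dimensional clasp number) and $c_+(K)$ the least number of positive ones.
Then
\begin{equation}\label{eqn:chain}
g_s,\ c_+\ \le\ U_s,\ c^*\ \le\ u_s\ \le\ u .
\end{equation}

The signature gives $r_+\ge-\sigma(K)/2$. The main theorem of Owens \cite[Theorem 2]{owens},
stated here for the mirror image, says that if equality holds then the double branched cover
of $K$ bounds a definite four-manifold of half-integer surgery type. Owens deduced that for
each $g\ge1$ some two-bridge knot has $g_s=g<U_s$, and Owens and Strle extended the theorem
to immersed disks \cite{os}. Once $r_+$ exceeds $-\sigma(K)/2$, the four-manifold in question
is indefinite and the method gives no further bound on $r_+$.

Juh\'asz and Zemke \cite{jz} and Feller and Park \cite{fp} later showed that $c^*-g_s$ is
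unbounded. Daemi and Scaduto \cite{ds} used singular instantons to show that $c_+-g_s$ is
unbounded, which proved Livingston's conjecture that $U_s-g_s$ is. In all of these examples
the slice genus tends to infinity, and the lower bound obtained is at most $2g_s$.
Livingston noted in \cite{liv2} that it was not known whether any knot has $g_s=1$ and
$c^*>2$, and to our knowledge this has remained open.

In this paper we give an obstruction which does not assume $r_+=-\sigma(K)/2$. It uses the
zero surgery $S^3_0(K)$ in place of the double branched cover. For a flat $SO(3)$ connection
$\alpha$ on a closed oriented three-manifold, let $h^i(\alpha)$ be the dimension of the $i$th
cohomology with coefficients in the associated flat $\rr^3$ bundle. Let $\rho(\alpha)$ be the
Atiyah--Patodi--Singer invariant of that bundle \cite{aps}. Our sign convention is that
\begin{equation}\label{eqn:aps}
\rho(\partial W,\alpha)=3\sigma(W)-\sigma(W;\alpha)
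\end{equation}
whenever $\alpha$ is a flat connection on a compact oriented four-manifold $W$. Here
$\sigma(W;\alpha)$ is the twisted signature.

\begin{maindef}\label{def:E}
For a knot $K$ let
$$\EE(K)=\sup_\alpha\,\bigl(6-\rho(\alpha)+h^1(\alpha)\bigr),$$
where $\alpha$ runs over the flat $SO(3)$ connections on $S^3_0(K)$ with $w_2\ne0$.
\end{maindef}

We say that $K$ \emph{dominates} $K'$ if for some $k\ge0$ there is a smooth null-homologous
annulus in $(S^3\times[0,1])\#^k\cpbar$ from $K\subset S^3\times0$ to
$K'\subset S^3\times 1$. The \emph{slicing degree} $\sd(K)$ (see \cite{qin}) is the least $d$
such that $K$ bounds a smooth disk of self-intersection $-d$ in some $B^4\#^l\cpbar$.
Blowing up a double point adds twice the exceptional class to a surface if the point is
positive, and does not change its class if the point is negative. Hence
$$\sd(K)\le4c_+(K),$$
and $K$ dominates every knot obtained from it by changing positive crossings. If $K$
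dominates $K'$ then $\sd(K)\ge\sd(K')$. We write $\TB$ for the maximal Thurston--Bennequin
number, which is positive for every nontrivial positive knot \cite{tanaka}.

\begin{maintheorem}\label{thm:main}
Let $K$ be a knot which dominates a knot $K_0$ with $\TB(K_0)>0$. If changing $r_+$ positive
crossings and any number of negative crossings turns $K$ into a slice knot, then $r_+>0$ and
$$\EE(K)\ge\frac1{r_+}.$$
More generally $\sd(K)>0$ and $\EE(K)\ge4/\sd(K)\ge1/c_+(K)$.
\end{maintheorem}

The theorem is useful because $\EE(K)$ can be small while the genus stays fixed. For
$m,n\ge1$ let $D_{m,n}$ be the double twist knot which bounds a plumbing of two unknotted
annuli with framings $-m$ and $-n$. It is a two-bridge knot of genus one; $D_{1,1}$ is the
right-handed trefoil and $D_{2,2}$ is $7_4$. We show that $\EE(D_{m,n})=1/m+1/n$.

\begin{maincor}\label{cor:twist}
For all $m,n\ge1$,
$$\frac{mn}{m+n}\le c_+(D_{m,n})\le u(D_{m,n})\le\min(m,n).$$
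If $n>m(m-1)$ then each of $c_+$, $U_s$, $c^*$, $u_s$ and $u$ takes the value $m$ on $D_{m,n}$.
\end{maincor}

For example $D_{3,7}$ has genus one and clasp number three. For comparison, the bound of
Daemi and Scaduto is $c_+(D_{m,n})\ge2(2m-1)(2n-1)/(4mn-1)$, which is always less than two.

We also determine all possible values of the pairs $(g_s,U_s)$, $(g_s,c^*)$ and $(g_s,u_s)$.
These invariants all vanish on slice knots, and for other knots the only constraint is
\eqref{eqn:chain}.

\begin{maincor}\label{cor:range}
Let $1\le g\le c$. There is a knot $K$, with Seifert genus and slice genus both equal to $g$,
such that
$$c_+(K)=U_s(K)=c^*(K)=u_s(K)=u(K)=c.$$
One may take $K$ to be a two-bridge knot. One may instead take $K$ to have trivial Alexander
polynomial, so that it is topologically slice \cite{fq}.
\end{maincor}

The knots studied by Owens belong to the following class, on which we find the slicing and
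unknotting numbers up to a universal factor.

\begin{maincor}\label{cor:four}
If $K$ is a two-bridge knot with $|\sigma(K)|$ equal to twice its genus, then
$$U_s(K)\le u_s(K)\le u(K)\le4U_s(K).$$
\end{maincor}

Theorem \ref{thm:main} complements Owens's theorem and does not contain it. Nor do we decide
whether $u_s(D_{m,n})=\min(m,n)$ for all $m$ and $n$. See Remarks \ref{rem:sharp} and
\ref{rem:Kn}.

The idea of bounding double points by instanton energy comes from Daemi and Scaduto
\cite{ds}; see \cite{disst} for their theory with general holonomy. We work with nonsingular
instantons. The energy gap at a lens space goes back to Fintushel and Stern \cite{fs} and
Furuta \cite{furuta}, and was applied to Whitehead doubles by Hedden and Kirk \cite{hk}.
Obtaining instantons from a symplectic embedding follows Kronheimer and Mrowka \cite{kmP}, and
our decomposition along tori is the one in Floer's excision theorem \cite{bd}.

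\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $X(K)$ be the trace of zero surgery on $K$ and $Y=S^3_0(K)$ its boundary. Let $T$ be a
generator of $H_2(X(K))$; it is represented by a surface in $Y$. For an $SO(3)$ connection
$A$ on a four-manifold we write $\kappa(A)$ for the Chern--Weil integral of $-p_1/4$. If $A$
is anti-self-dual then the integrand is a fixed positive multiple of $|F_A|^2$, and we call
$\kappa(A)$ the energy.

The proof has three steps. A nonzero Donaldson invariant provides instantons of index zero on
blow-ups of $X(K)$. The index theorem bounds their energy above by $\EE(K)/16$. A disk of
square $-d$ gives a sphere, near which the energy is at least $1/(4d)$.

\begin{lemma}\label{lem:embed}
Let $K$ be as in Theorem \ref{thm:main} and let $l\ge0$. Then $X=X(K)\#^l\cpbar$ embeds in a
closed simply connected four-manifold $M$ with $b^+(M)>1$ and a nonzero Donaldson invariant
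$D^w_M(z)$, where
\begin{enumerate}
\item $w\in H^2(M;\zz)$ is odd on $T$ and zero on the $l$ exceptional classes, and
\item $z$ is a monomial in the point class and a class $h$ coming from $H_2(M\setminus X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a Legendrian representative of $K_0$ with Thurston--Bennequin number $1$. Attach a
$-2$-framed handle to $X(K_0)$ along a Legendrian meridian. The result $X'$ is a simply
connected Stein domain \cite[Chapter 11]{gs} with intersection form
$\left(\begin{smallmatrix}0&1\\1&-2\end{smallmatrix}\right)$.

By a theorem of Etnyre, Min and Mukherjee \cite{emm}, every closed connected contact
three-manifold has a simply connected strong symplectic cap containing the Gompf nucleus
$N_2$. Capping $X'$ gives a closed simply connected symplectic manifold $(M_0,\omega)$. Both
$X'$ and $N_2$ have $b^+=1$, so $b^+(M_0)>1$. The nucleus contains a surface of genus two and
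square two, formed from a section and two fibres, so $M_0$ has simple type
\cite[Theorem 8.1]{kmS}. The class $[\omega]$ vanishes on $X'$. After a small perturbation and
a rescaling it is integral and still vanishes on $X'$. Let $h$ be its Poincar\'e dual, and let
$w$ be dual to the $-2$-sphere in $X'$. Then $h\cdot T=0$ and $w(T)=\pm1$.

Sivek \cite[Theorem 1.1]{sivek} proved that for a closed symplectic four-manifold of simple
type with $b_1=0$ and $b^+>1$, and $h$ dual to an integral symplectic class, the Donaldson
series is nonzero on $h$ for every $w$. Thus $D^w_{M_0}(z)\ne0$ for some monomial $z$ in $h$
and the point class.

Since $K$ dominates $K_0$, the trace $X(K)$ embeds in some $X(K_0)\#^k\cpbar$, as the union of
$B^4$ with a neighbourhood of the annulus and the core of the two-handle. The annulus is
null-homologous, so the framing is zero and the generators $T$ correspond. As $h\cdot T=0$, the
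class $h$ comes from the complement of $X(K)$. Now blow up $l$ points of $X(K)$ to obtain
$M=M_0\#^{k+l}\cpbar$. Extending $w$ by zero, we have $D^w_M(z)=D^w_{M_0}(z)$ by the blow-up
formula \cite{fsb}.
\end{proof}

Let $\nu$ be the disk bundle over $S^2$ with Euler number $-d\le0$. Fix a metric on $\nu$ which
is a product near the boundary, and let $U_i=\nu\cup([0,i]\times\partial\nu)$.

\begin{lemma}\label{lem:gap}
For $i=1,2,\dots$ let $A_i$ be an anti-self-dual $SO(3)$ connection on $U_i$ with $w_2\ne0$,
and suppose that the energies are bounded. Then $d>0$ and $\liminf\kappa(A_i)\ge1/(4d)$.
\end{lemma}

\begin{proof}
By Uhlenbeck compactness and removal of singularities, a subsequence converges away from
finitely many points to an anti-self-dual connection $A$ on
$\nu\cup([0,\infty)\times\partial\nu)$, with $w_2\ne0$ and
$\kappa(A)\le\liminf\kappa(A_i)$. As $\nu$ is simply connected, $A$ is not flat, so
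$\kappa(A)>0$. Since the energy is finite, the bundle admits a flat connection over
$\partial\nu$. This rules out $d=0$, because a flat bundle on $S^2\times S^1$ is trivial over
$S^2$.

So $\partial\nu$ is a lens space and $A$ converges on the end to a flat connection, whose
holonomy is a rotation by $2\pi j/d$ for some $j$. This flat connection is also the boundary
value of a connection on $\rr\oplus L$, where $L$ is the line bundle of degree $j$ on $\nu$.
For that connection the integral of $p_1$ is $-j^2/d$. The integrals of $p_1$ for two
connections with the same flat limit differ by an integer. Hence $\kappa(A)$ is a positive
multiple of $1/(4d)$.
\end{proof}

\begin{proposition}\label{prop:sphere}
Let $X$ and $w$ be as in Lemma \ref{lem:embed}. Suppose $X$ contains a smooth sphere $S$ with
$S\cdot S=-d\le0$ and $w(S)$ odd. Then $d>0$, and there is a flat $SO(3)$ connection $\alpha$
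on $Y$ with $w_2\ne0$ and
$$6-\rho(\alpha)+h^1(\alpha)\ge4/d.$$
\end{proposition}

\begin{proof}
Let $X^+=X\cup([0,\infty)\times Y)$. Choose metrics $g_i$ on $X^+$ such that $U_i$ is
isometric to a neighbourhood of $S$, and such that on the end and on a collar of $Y$ in $X$
each $g_i$ is the same product metric.

Since $w$ is odd on a surface in $Y$, every flat connection on the corresponding bundle over
$Y$ has $h^0=0$. Thus the instanton Floer homology of $(Y,w)$ is defined, and $D^w_M(z)$ is
the pairing of the relative invariant of $X$ with a relative invariant of its complement
\cite{bd,don}. Therefore the relative invariant of $X$ is nonzero. For each metric $g_i$ and
each generic holonomy perturbation, this invariant is represented by a count of index zero
solutions of the perturbed anti-self-duality equation on $X^+$. The perturbation may be taken
arbitrarily small, and supported on the collar and the end (see \cite[Section 3]{kmK}).

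Choose such perturbations tending to zero with $i$. We obtain solutions $A_i$ of index zero,
with $A_i$ asymptotic to a nondegenerate critical point $\alpha_i$ of a perturbed
Chern--Simons functional $CS+f_i$. After passing to a subsequence and changing gauge, the
$\alpha_i$ converge to a flat connection $\alpha$ with $w_2\neq0$.

On the end, $A_i$ is a downward gradient trajectory of $CS+f_i$, so the end contributes at
least $-2\sup|f_i|$ to $\kappa(A_i)$. On the collar, $F^+_{A_i}$ tends to zero uniformly.
Elsewhere $A_i$ is anti-self-dual. Hence
\begin{equation}\label{eqn:local}
\kappa(A_i|_{U_i})\le\kappa(A_i)+o(1).
\end{equation}

To bound $\kappa(A_i)$ we use the index theorem \cite{aps}, \cite[Chapter 8]{mmr}. Let $A$ be
a connection on $X^+$ which equals $\alpha$ far along the end. Let $\delta>0$ be smaller than
the absolute value of every nonzero eigenvalue of the extended Hessian of $CS$ at $\alpha$.
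On Sobolev spaces with weight $e^{\delta t}$, the operator $d_A^*\oplus d_A^+$ has index
\begin{equation}\label{eqn:index}
8\kappa(A)-\tfrac32\bigl(\chi(X)+\sigma(X)\bigr)
+\tfrac12\bigl(\rho(\alpha)-h^0(\alpha)-h^1(\alpha)\bigr).
\end{equation}
Here $\chi(X)+\sigma(X)=2$ and $h^0(\alpha)=0$.

For large $i$, neither of $\pm\delta$ is an eigenvalue of the extended Hessian at any point of
the straight path from $(\alpha_i,f_i)$ to $(\alpha,0)$. Deform $A_i$ far along the end using
this path, and turn off the perturbation. This preserves the weighted index and changes
$\kappa$ by $o(1)$. Imposing exponential decay cannot increase the index, so the weighted
index is at most zero. By \eqref{eqn:index},
$$16\kappa(A_i)\le6-\rho(\alpha)+h^1(\alpha)+o(1).$$
The proposition follows from this, \eqref{eqn:local} and Lemma \ref{lem:gap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a disk of square $-d$ bounded by $K$ in $B^4\#^l\cpbar$, with $d=\sd(K)$. Its union with
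the core of the two-handle is a sphere $S\subset X(K)\#^l\cpbar$ of square $-d$. The class of
$S$ is $\pm T$ plus a combination of exceptional classes, so $w(S)$ is odd. By Proposition
\ref{prop:sphere}, $d>0$ and $\EE(K)\ge4/d$. Finally $d\le4c_+(K)\le4r_+$.
\end{proof}

\section{Examples}\label{sec:examples}

To apply Theorem \ref{thm:main} we need to find the flat connections on $S^3_0(K)$ and their
$\rho$ invariants. Besides \eqref{eqn:aps}, which implies that $\rho$ is additive under
connected sum, we use the surgery formula of Casson and Gordon \cite[Lemma 3.1]{cg}. Let $J$
be a knot, $s$ an integer and $0<j<|s|$. If $\beta_j$ is the flat $SO(3)$ connection on
$S^3_s(J)$ with cyclic holonomy which sends a meridian to a rotation by $2\pi j/|s|$, then
\begin{equation}\label{eqn:cg}
\rho(S^3_s(J),\beta_j)=2\left(\sign s-\sigma_J(e^{2\pi ij/|s|})-\frac{2j(|s|-j)}{s}\right).
\end{equation}
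Here $\sigma_J(\zeta)$ is the signature of the possibly degenerate form
$(1-\zeta)V+(1-\bar\zeta)V^T$, for $V$ a Seifert matrix. The factor $2$ appears because the
complexified bundle is the sum of a trivial line and two conjugate flat lines.

\subsection{Traces of knots of genus one}

From now on $T$ denotes an oriented torus. By a \emph{handle} $H=(\gamma,J,f)$ we mean a
two-handle attached to $T\times D^2$ as follows. Take an essential simple closed curve
$\gamma$ in a fibre of $T\times\partial D^2$, tie a local knot $J$ in it, and use the framing
$f$ relative to the framing given by the fibre. Write $N(H_1,\dots,H_r)$ for $T\times D^2$ with
handles attached near distinct fibres.

If $\gamma_1$ and $\gamma_2$ meet once, then
$N((\gamma_1,J_1,f_1),(\gamma_2,J_2,f_2))$ is the trace $X(K)$, where $K$ bounds a plumbing of
two annuli with cores $J_i$ and framings $f_i$. Indeed, the Kirby diagram of $T\times D^2$ is
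the Borromean rings, with two components dotted and one $0$-framed \cite{gs}. The curves
$\gamma_i$ are meridians of the dotted circles, and cancelling the two one-handles leaves the
knot $K$ with framing $0$. The fibre $T$ generates $H_2(X(K))$.

All flat $SO(3)$ connections in this section have $w_2[T]\ne0$. On $T$ itself there is just
one up to isomorphism. It sends any basis of $\pi_1(T)$ to half-turns about two perpendicular
axes, and its twisted cohomology vanishes in all degrees. For $N=N(H_1,\dots,H_r)$ and a flat
connection $\alpha$ on $\partial N$, put
$$e(N,\alpha)=3\bigl(\chi(N)+\sigma(N)\bigr)-\rho(\alpha)+h^1(\alpha).$$
When $N=X(K)$ this is the quantity in Definition \ref{def:E}.

Let $P(H)$ be the result of the surgery on $T\times[0,1]$ determined by $H$. Identifying its
two ends gives $\partial N(H)$, while $\partial N(H_1,H_2)$ is the union of $P(H_1)$ and
$P(H_2)$ along two tori.

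\begin{lemma}\label{lem:add}
A flat connection $\alpha$ on $P(H)$ extends to $\partial N(H)$, and the value
$e(H,\alpha)$ of $e(N(H),\cdot)$ on the extension does not depend on the extension. For a
flat connection $\alpha$ on $\partial N(H_1,H_2)$,
$$e(N(H_1,H_2),\alpha)=e(H_1,\alpha|_{P(H_1)})+e(H_2,\alpha|_{P(H_2)}).$$
\end{lemma}

\begin{proof}
An extension amounts to an isomorphism between the restrictions to the two ends of $P(H)$,
and these restrictions are isomorphic.

The manifold $N(H_1,H_2)$ is the union of $N(H_1)\sqcup N(H_2)$ and a cobordism $C$ with
$\chi(C)=0$. This cobordism is built from either of its ends by attaching $T\times I\times I$
along $T\times I\times\partial I$. Given $\alpha$ on $\partial N(H_1,H_2)$, any extension
$\alpha_1$ of $\alpha|_{P(H_1)}$ determines a flat connection on $C$, and so an extension
$\alpha_2$ of $\alpha|_{P(H_2)}$. As $T$ is acyclic, the inclusion of either end into $C$ is an
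isomorphism on twisted homology. Thus $h^1(\alpha)=h^1(\alpha_1)+h^1(\alpha_2)$ and
$\sigma(C;\alpha)=0$. By \eqref{eqn:aps} and Novikov additivity,
$$e(N(H_1,H_2),\alpha)=e(N(H_1),\alpha_1)+e(N(H_2),\alpha_2).$$

The same argument applies with $H_2$ omitted, so that $N(H_2)$ is replaced by $T\times D^2$.
On $T\times\partial D^2$ the holonomy of $\alpha_2$ lies in the Klein four-group, which is its
own centraliser. So $\alpha_2$ is preserved by a reflection of $\partial D^2$, and
$\rho(\alpha_2)=0$. Also $h^1(\alpha_2)=0$, and hence $e(T\times D^2,\alpha_2)=0$. This shows
that $e(N(H_1),\alpha_1)$ is the same for all extensions $\alpha_1$.
\end{proof}

We next describe a flat connection $\alpha$ on $P(H)$, where $H=(\gamma,J,f)$. Write
$P(H)=P_0\cup E_J$, where $P_0$ is the product of $\gamma$ with a pair of pants and $E_J$ is
the exterior of $J$. The meridian $\mu$ of $J$ is one boundary curve of the pair of pants, and
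if $\lambda$ is the longitude of $J$ then
\begin{equation}\label{eqn:glue}
\gamma\lambda\mu^f=1\quad\text{in }\pi_1(\partial E_J).
\end{equation}
The holonomy of $\gamma$ is a half-turn. The other two boundary curves of the pair of pants
lie in fibres, and their holonomies are half-turns about axes perpendicular to that of
$\gamma$. So the holonomy of $\mu$ is a rotation about the axis of $\gamma$, through some
angle $\theta$. The restriction of $\alpha$ to $P_0$ is determined up to isomorphism by
$\pm\theta$.

Over $P_0$ the flat bundle splits as $\ell\oplus\ell^\perp$, where $\ell$ is the axis of
$\gamma$. Since $\gamma$ acts on $\ell^\perp$ by $-1$, this summand is acyclic on $P_0$ and on
$\partial E_J$. The line bundle $\ell$ is trivial on $\partial E_J$. Filling in the boundary
curve $\mu$ of the pair of pants gives an annulus on which $\ell$ is acyclic. It follows that
$H^0(P_0;\alpha)=0$, and that $H^1(P_0;\alpha)$ maps isomorphically to the line in
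$H^1(\partial E_J;\alpha)=H^1(\partial E_J;\rr)$ of classes which vanish on $\gamma$. Suppose
that $H^1(E_J;\alpha)$ maps isomorphically to a different line. Then the Mayer--Vietoris
sequence gives
\begin{equation}\label{eqn:h1}
h^1(\partial N(H),\alpha)=\dim H^1(P(H);\alpha)=1-\dim H^0(E_J;\alpha).
\end{equation}

\subsection{Double twist knots}

Let $O$ denote the unknot.

\begin{lemma}\label{lem:unknot}
Let $H=(\gamma,O,-m)$ with $m\ge1$. The flat connections on $P(H)$ are given by
$\theta=k\pi/m$ with $k$ odd and $0<k<2m$. They have $h^0=h^1=0$ on $\partial N(H)$, and
$$e(H,\alpha)=2-\frac{k(2m-k)}m\le\frac1m,$$
with equality when $k=1$.
\end{lemma}

\begin{proof}
The relation \eqref{eqn:glue} reads $\gamma=\mu^m$, which gives the values of $\theta$. On the
solid torus $E_O$ we have $\dim H^0=1$, and $H^1$ is the line of classes vanishing on
$\gamma-m\mu$. So $h^1=0$ by \eqref{eqn:h1}, and $h^0=0$ because $T$ is acyclic.

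We compute $e$ on $N=N(H,H)$. Write $T\times\partial D^2=\gamma\times F$, and choose a disk
$\Delta$ in the torus $F$ such that $\gamma\times\Delta$ contains both attaching circles. A
collar on $\gamma\times\Delta$ together with the two handles is the disk bundle $\nu$ over
$S^2$ with Euler number $-2m$. In $\pi_1(\partial\nu)$ the meridians of the two attaching
circles are mutually inverse generators $\mu^{\pm1}$, and $\gamma=\mu^m$. Thus $N$ is the union
of $(T\times D^2)\sqcup\nu$ and a cobordism $C$, which joins the two boundaries along the solid
torus $\gamma\times\Delta$.

Give $T\times\partial D^2$ the flat connection pulled back from $T$, and give
$\partial\nu=S^3_{-2m}(O)$ the connection $\beta_k$. Both have a half-turn as holonomy along
$\gamma$, so they define a flat connection on $C$. Its restriction $\alpha'$ to $\partial N$
has $\theta=\pm k\pi/m$ on each copy of $P(H)$. By Lemma \ref{lem:add},
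$e(N,\alpha')=2e(H,\alpha)$.

The splitting $\ell\oplus\ell^\perp$ extends over $C$. The summand $\ell^\perp$ is acyclic on
$T\times\partial D^2$, on $\partial\nu$ and on $\gamma\times\Delta$, and so on $C$. The summand
$\ell$ extends over $N$ and is trivial on $\nu$. It defines a double cover of $N$ which has
the form $N(H,H,H,H)$. With $r$ copies of $H$, the intersection form is zero on the fibre, and
modulo the fibre it is $-m\sum c_i^2$ on $\{c\in\zz^r:\sum c_i=0\}$. So the signature is
$1-r$. Therefore $\sigma(N)=-1$ and $\sigma(N;\ell)=-3-(-1)=-2$. As $\sigma(\nu)=-1$, Novikov
additivity gives $\sigma(C)=0$ and $\sigma(C;\alpha')=-1$. By \eqref{eqn:aps} and
\eqref{eqn:cg},
$$\rho(\partial N,\alpha')=\rho(\partial\nu,\beta_k)+1=-1+\frac{2k(2m-k)}m .$$
Since $\chi(N)+\sigma(N)=1$ and $h^1(\alpha')=0$, we get $e(N,\alpha')=4-2k(2m-k)/m$. Finally
$k(2m-k)\ge2m-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:twist}]
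Lemmas \ref{lem:add} and \ref{lem:unknot} give $\EE(D_{m,n})=1/m+1/n$. Changing a positive
crossing in one of the two bands lowers $m$ or $n$ by one. So $D_{m,n}$ dominates the
right-handed trefoil, which has $\TB=1$, and Theorem \ref{thm:main} gives
\begin{equation}\label{eqn:sdD}
4c_+(D_{m,n})\ge\sd(D_{m,n})\ge\frac{4mn}{m+n}.
\end{equation}
Untwisting either band completely gives the unknot, so $u\le\min(m,n)$. The inequality
$mn/(m+n)>m-1$ is equivalent to $n>m(m-1)$, and the last statement follows from
\eqref{eqn:chain}.
\end{proof}

\subsection{Topologically slice knots}

For odd $q\ge3$ let $T_{2,q}$ be the positive torus knot. Let $W_{m,q}$ be the boundary of a
plumbing of an unknotted annulus with framing $-m$ and an annulus with core $T_{2,q}$ and
framing $0$.

\begin{lemma}\label{lem:torus}
If $H=(\gamma,T_{2,q},0)$ then $e(H,\alpha)\le5/(2q)$ for every flat connection $\alpha$ on
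$P(H)$.
\end{lemma}

\begin{proof}
Put $J=T_{2,q}$. Then $\pi_1(E_J)=\langle x,y\mid x^2=y^q\rangle$, with
$\mu=xy^{-(q-1)/2}$ and central element $z=x^2=\lambda\mu^{2q}$. By \eqref{eqn:glue} the
holonomy of $\lambda$ is a half-turn, so the restriction of $\alpha$ to $E_J$ lifts to an
irreducible $SU(2)$ representation. In such a representation $z=-1$, the element $x$ has
eigenvalues $\pm i$, and $y$ has eigenvalues $e^{\pm\pi ij/q}$ with $j$ odd and $0<j<q$ (see
\cite{klassen}). The axes of $x$ and $y$ are not parallel, so the trace of $\mu$ has absolute
value less than $2\cos(\pi j/2q)$. That is, $\pi j/q<\theta<2\pi-\pi j/q$. In $SO(3)$ we have
$z=1$, so $\gamma=\mu^{2q}$ and
\begin{equation}\label{eqn:k}
\theta=\frac{k\pi}{2q},\qquad k\text{ odd},\qquad 2j+1\le k\le4q-2j-1.
\end{equation}

We have $H^0(E_J;\alpha)=0$. Since $z$ is central, inflation gives
$H^1(E_J;\alpha)\cong H^1(\zz/2*\zz/q;\alpha)$, which has dimension $2+2-3=1$. By Poincar\'e
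duality its image in $H^1(\partial E_J;\rr)$ is a line, and this must be the line of classes
vanishing on $z=2q\mu-\gamma$. Extend $\alpha$ to $Z=\partial N(H)$. By \eqref{eqn:h1} we have
$h^1(Z,\alpha)=1$.

Let $C$ be the cobordism given by attaching a two-handle to $Z$ along $z\subset\partial E_J$,
with the framing given by this torus. Its other end is the connected sum of the Dehn fillings
along $z$ of the two sides of the torus:
$$Z^+=Z'\,\#\,S^3_{2q}(J),\qquad Z'=\partial N(H'),\qquad H'=(\gamma,O,-2q).$$
Here $S^3_{2q}(J)$ is a connected sum of lens spaces with fundamental groups $\zz/2$ and
$\zz/q$, generated by $x$ and $y$ \cite{moser}. The connection $\alpha$ extends over $C$
because $z$ has trivial holonomy.

In $Z$ the curve $\lambda$ bounds in $E_J$, and $\mu$ bounds a punctured torus outside $E_J$.
So $z$ is null-homologous and its framing is $+2q$, just as in $S^3$. Thus $\sigma(C)=1$.

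We claim that $\sigma(C;\alpha)=0$. By Lemma \ref{lem:unknot}, $h^0=h^1=0$ on $Z'$. So the
spaces of $1$-cocycles of the three free factors of $\pi_1(Z^+)$ have dimensions $3$, $2$ and
$2$, and $h^1(Z^+,\alpha)=4$. Consider the exact sequence with twisted coefficients
$$H_2(Z^+)\to H_2(C)\to H_2(C,Z^+)\to H_1(Z^+)\to H_1(C).$$
The last three terms have dimensions $3$, $4$ and at most $h^1(Z,\alpha)=1$. Hence the third
map is injective and the first is onto, which proves the claim. By \eqref{eqn:aps},
$$\rho(Z,\alpha)=\rho(Z',\alpha)+\rho(S^3_{2q}(J),\alpha)-3.$$

By additivity, $\rho(S^3_{2q}(J),\alpha)$ depends only on the conjugacy classes of the
holonomies of $x$ and $y$. These are rotations by $\pi$ and $2\pi j/q$, as they are for
$\beta_j$. Since $\sigma_J(e^{\pi ij/q})=-j$, formula \eqref{eqn:cg} gives
$$\rho(S^3_{2q}(J),\alpha)=2-2j+2j^2/q.$$
Both $N(H)$ and $N(H')$ have $\chi=1$ and $\sigma=0$. Using Lemma \ref{lem:unknot} and then
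\eqref{eqn:k}, we find
\begin{align*}
e(H,\alpha)&=e(H',\alpha)+4-\rho(S^3_{2q}(J),\alpha)\\
&=4+2j-\frac{2j^2}q-\frac{k(4q-k)}{2q}\\
&\le2-2j+\frac{4j+1}{2q}\ \le\ \frac5{2q}.\qedhere
\end{align*}
\end{proof}

Changing positive crossings in the unknotted band takes $W_{m,q}$ to $W_{1,q}$, the positive
untwisted Whitehead double of $T_{2,q}$. This knot has $\TB=1$ because $\TB(T_{2,q})\ge0$
\cite{rud}. By Lemmas \ref{lem:add}, \ref{lem:unknot} and \ref{lem:torus} and Theorem
\ref{thm:main},
\begin{equation}\label{eqn:sdW}
\sd(W_{m,q})\ge4\left(\frac1m+\frac5{2q}\right)^{-1}.
\end{equation}
The right side exceeds $4(m-1)$ when $2q>5m(m-1)$.

\subsection{Knots of arbitrary genus}

Let $K(a_1,b_1,\dots,a_g,b_g)$ be the boundary of a linear plumbing of $2g$ unknotted annuli
with framings $-a_1,-b_1,\dots,-a_g,-b_g$. This is a 4-plat with one twist region for each
entry, and every two-bridge knot of genus $g$ has this form with all entries nonzero. The
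signature is $-2g$ exactly when all entries are positive, and then the slice genus is $g$.
Three properties are visible in the 4-plat diagram.
\begin{enumerate}
\item A positive entry is lowered by one by changing a positive crossing.
\item Consecutive entries $a,0,a'$ may be replaced by the single entry $a+a'$.
\item If the first or last entry is $0$, it may be deleted along with its neighbour.
\end{enumerate}
Suppose that all entries are positive. Put $A_j=a_1+\dots+a_j$ and $B_j=b_j+\dots+b_g$, with
$A_0=B_{g+1}=0$. Lowering $b_1,\dots,b_{j-1}$ and $a_{j+1},\dots,a_g$ to zero shows that
$K=K(a_1,\dots,b_g)$ dominates $D_{A_j,B_j}$. Lowering $a_1,\dots,a_j$ and
$b_{j+1},\dots,b_g$ to zero unknots $K$. By \eqref{eqn:sdD},
\begin{equation}\label{eqn:twobridge}
\max_{1\le j\le g}\frac{A_jB_j}{A_j+B_j}\le c_+(K)\le u(K)\le\min_{0\le j\le g}(A_j+B_{j+1}).
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:range}]
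Choose positive integers $a_1,\dots,a_g$ with sum $c$. By \eqref{eqn:chain} it is enough to
find knots of the stated kinds with $c_+>c-1$ and $u\le c$.

For the two-bridge example take any positive $b_1,\dots,b_g$ with $b_g>c(c-1)$, and apply
\eqref{eqn:twobridge} with $j=g$.

For the second example choose an odd $q\ge3$ with $2q>5c(c-1)$. Start with the plumbed surface
for $K(a_1,0,a_2,0,\dots,a_g,0)$, and tie $T_{2,q}$ in each of its $g$ bands of framing zero,
keeping the framings. Let $K$ be the boundary of the new surface. The matrix $V-tV^T$ is
tridiagonal with every second diagonal entry zero, so the Alexander polynomial is trivial.
An annulus with core $J$ and framing at most $\TB(J)$ is quasipositive \cite{rud}, and so is a
plumbing of such annuli \cite{rudP}. Hence the slice genus and Seifert genus of $K$ are both
$g$ \cite{rudQ}. Properties (1) and (3) hold for an unknotted band even if its neighbour is
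knotted, so lowering every $a_i$ to zero shows that $u(K)\le c$.

Tying a knot in a band is a satellite operation. Satellite operations preserve domination,
since one may insert the product of the pattern with an interval into a neighbourhood of the
annulus. As $T_{2,q}$ dominates the unknot, $K$ dominates the knot obtained by untying the
first $g-1$ knotted bands. By (2) this knot is $W_{c,q}$. Now \eqref{eqn:sdW} gives
$4c_+(K)\ge\sd(K)>4(c-1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:four}]
The invariants in the statement are unchanged by reflection, so we may assume that
$K=K(a_1,\dots,b_g)$ with all entries positive. Let $t=\max_j\min(A_j,B_j)$. The left side of
\eqref{eqn:twobridge} is at least $t/2$. Let $j\ge0$ be the largest index with $A_j\le t$.
Either $j=g$ or $A_{j+1}>t$, and in both cases $B_{j+1}\le t$. Thus
$u(K)\le2t\le4c_+(K)\le4U_s(K)$.
\end{proof}

\begin{remark}\label{rem:sharp}
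It is natural to ask whether $c_+(D_{m,n})=m$ whenever $m\le n$. Corollary \ref{cor:twist}
proves this for $n>m(m-1)$, and in the remaining cases it determines $c_+$ only to within a
factor of two. The loss does not come from the energy estimates. Applied to disjoint spheres
of squares $-d_i$, each odd on $w$, the proof of Proposition \ref{prop:sphere} gives
$\sum4/d_i\le\EE(K)$. Compressing two fibres of $X(D_{m,n})$ along the cores of the two
handles, and blowing up the double points, produces disjoint spheres of squares $-4m$ and
$-4n$. For this pair the inequality is an equality.
\end{remark}

\begin{remark}\label{rem:Kn}
For $7_4$, Theorem \ref{thm:main} gives only $c_+\ge1$, while $c_+=2$ by \cite{owens,os}. More
generally, the knot $K_g$ of \cite{owens} is, up to reflection, $K(2,2,\dots,2)$ with $2g$
entries. Owens suggested that $U_s(K_g)=2g$. Our bounds are strongest for knots with long
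twist regions, and they do not settle this.
\end{remark}

\end{document}
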